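\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem,algorithm,tikz}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\renewcommand\O{\mathcal O}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\E}{\mathbf{E}}

\title{Optimal Low-Diameter Decompositions of Planar Digraphs:\\ The Loss is $\Theta(\log\log n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines how well planar directed graphs can be decomposed into clusters of low diameter.

Every planar digraph has a directed low-diameter decomposition with loss $\O(\log\log n)$. The best previous bound was the $\O(\log n\log\log n)$ that holds for all digraphs. We also prove a matching $\Omega(\log\log n)$ lower bound, so the constant-loss theorem of Klein, Plotkin and Rao does not extend to planar digraphs. For decompositions with diameter $D$ and separation $d$, the optimal clustering probability is $\exp(-\frac dD\cdot\Theta(\log\log n))$, already when $D/d$ is a large constant.

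Consequently, the standard relaxations of symmetric multicut and subset feedback arc set have integrality gap $\Theta(\log\log k)$ in planar digraphs with $k$ demands. The cut relaxation of planar directed Steiner tree with $k$ terminals has gap $\Omega(\log\log k)$.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper proves matching upper and lower bounds for low-diameter decompositions (LDDs) of planar directed graphs, both with and without separation.

An LDD breaks a graph at random into clusters of small diameter while cutting each short edge only rarely. In undirected graphs there are two classical results. General graphs have loss $\Theta(\log n)$~\cite{Bar96}, and planar graphs have constant loss~\cite{KPR93}. The second result lies behind many of the improved flow-cut gaps, embeddings and approximation algorithms known for planar graphs.

Directed LDDs became prominent through the near-linear time algorithm for negative-length shortest paths~\cite{BNW22}. The first classical result now has a directed counterpart~\cite{BFHL25,Li25}, which Haeupler, Hlad\'ik, Wang and Zhang~\cite{HHWZ25} extended to separation and sub-logarithmic diameters. We determine the counterpart of the second result.

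Section~\ref{sec:general} states what is known for general digraphs, and Section~\ref{sec:planar} what is known for planar graphs. Section~\ref{sec:results} presents our results and techniques. We prove the upper bound in Section~\ref{sec:upper}, the lower bound in Section~\ref{sec:lower}, and the integrality gaps in Section~\ref{sec:gaps}.

\subsection{Low-Diameter Decompositions of General Digraphs}\label{sec:general}

Let $G=(V,E)$ be a digraph with $n$ vertices and edge lengths $d_e\ge0$. An \emph{ordered clustering} is a partition of $V$ into a sequence of \emph{clusters}. It has \emph{diameter} $D$ if $\dist_G(u,v)\le D$ whenever $u$ and $v$ share a cluster. An edge $(u,v)$ is \emph{cut} if the cluster of $u$ comes after the cluster of $v$. An \emph{LDD with loss $\beta$} is a distribution over ordered clusterings of diameter $D$ such that
\[
\Pr(e\text{ is cut})\le\frac{d_e}{D}\cdot\beta\qquad\text{for every edge }e.
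\]

\begin{theorem}[General Digraphs \cite{BFHL25,Li25}, building on \cite{Sey95}]\label{thm:general}
For every $D>0$, every digraph has an LDD with loss $\O(\log n\log\log n)$.
\end{theorem}

A \emph{partial} clustering may leave some vertices unclustered. It is \emph{$d$-separated} if $\dist_G(u,v)>d$ whenever the cluster of $u$ comes after the cluster of $v$.

\begin{theorem}[General Digraphs with Separation \cite{HHWZ25}]\label{thm:general-sep}
Let $\epsilon>0$ be a small constant and $d\le\epsilon D/\log\log n$. Every digraph has a random $d$-separated partial clustering of diameter $D$ in which each vertex is clustered with probability at least $\exp(-\frac dD\cdot\O(\log n\log\log n))$.
\end{theorem}

\subsection{Planar Low-Diameter Decompositions -- Undirected and Directed}\label{sec:planar}

An undirected graph is the special case in which every edge has a reverse edge of the same length.

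\begin{theorem}[Undirected Planar Graphs \cite{KPR93}]\label{thm:kpr}
For every $D>0$, every undirected planar graph has an LDD with loss $\O(1)$.
\end{theorem}

There are reasons to expect the same for planar digraphs. The $\log\log n$ factor in Theorem~\ref{thm:general} comes from Seymour's rounding of the feedback arc set relaxation, and in planar digraphs this relaxation is integral by the Lucchesi--Younger theorem~\cite{LY78}. Constant loss is also known for series-parallel digraphs and for bounded pathwidth~\cite{SSS19,AF26}.

Yet, as far as we know, planarity had given no improvement over Theorem~\ref{thm:general}. Kawarabayashi and Sidiropoulos~\cite{KS21} obtain loss $\O(\log^2n)$ for the stronger notion of a quasipartition. An and Filtser~\cite{AF26}, who study LDDs of structured digraphs, note that the general bound is the one used for planar digraphs. They also remark that a factor $\log n$ seems hard to avoid with separators.

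\section{Results and Technical Overview}\label{sec:results}

\subsection{Our Results}

The answer lies strictly between the bounds of Theorems~\ref{thm:general} and~\ref{thm:kpr}.

\begin{theorem}[Planar Directed LDDs]\label{thm:main}
For every $D>0$, every planar digraph has an LDD with loss $\O(\log\log n)$, which can be sampled in polynomial time. For every large $n$, there are a planar digraph with at most $n$ vertices and a value of $D$ for which every LDD has loss $\Omega(\log\log n)$.
\end{theorem}

For separated clusterings we determine the trade-off between separation and clustering probability, up to the constant in the exponent.

\begin{theorem}[Planar Directed LDDs with Separation]\label{thm:sep}
Let $d\le D/184$. Every planar digraph has a random $d$-separated partial clustering of diameter $D$ such that, for every vertex $v$,
\[
\Pr(v\text{ is clustered})\ge\exp\Big(-\frac dD\cdot\O(\log\log n)\Big).
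\]
For every ratio $D/d\in[1,\sqrt n]$, no guarantee better than $\exp(-\frac dD\cdot\Omega(\log\log n))$ holds for all planar digraphs with $n$ vertices.
\end{theorem}

Unlike Theorem~\ref{thm:general-sep}, this applies to constant ratios $D/d$, where the optimal probability is $(\log n)^{-\Theta(d/D)}$. The upper bounds extend to every fixed genus (Remark~\ref{rem:genus}).

We give three applications to digraphs with edge costs. In \emph{symmetric multicut}~\cite{KPRT97}, one deletes edges so that none of $k$ given pairs of vertices lies in a common strongly connected component. In \emph{subset feedback arc set}, one deletes edges so that none of $k$ special edges lies on a directed cycle. Both have $\O(\log k\log\log k)$-approximations in general digraphs~\cite{ENRS00}. In \emph{directed Steiner tree}, one buys edges so that a root reaches $k$ terminals. For planar digraphs, Friggstad and Mousavi~\cite{FM23} gave an $\O(\log k)$-approximation, and Chekuri et al.~\cite{CJKZZ24} bounded the gap of the cut relaxation by $\O(\log^2k)$.

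\begin{theorem}[Integrality Gaps]\label{thm:gaps}
In planar digraphs:
\begin{enumerate}[noitemsep]
\item The standard relaxations of symmetric multicut and subset feedback arc set have worst-case integrality gap $\Theta(\log\log k)$. Both problems have randomized polynomial-time $\O(\log\log k)$-approximations.
\item The cut relaxation of directed Steiner tree has worst-case integrality gap $\Omega(\log\log k)$.
\end{enumerate}
\end{theorem}

\subsection{Our Techniques}

\paragraph{Paying once for a whole recursion.}
Suppose that balls are carved with truncated exponential radii, that at most $h$ balls can affect a given vertex, and that carved balls are not cut again. It is known that the loss is then $\O(\log h)$~\cite{Bar96,AGGNT19}. Kamma and Krauthgamer~\cite{KK17} combine this with shortest-path separators in undirected graphs. Their idea lets us partition a planar digraph into subsets of out-balls with loss $\O(\log\log n)$. The difficulty is that an out-ball can have large diameter. The algorithms for general digraphs recurse into it, which we cannot afford.

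\paragraph{One-way pairs.}
Call $(u,v)$ \emph{one-way} if $\dist(u,v)$ is small and $\dist(v,u)$ is large. Without one-way pairs, out-balls do have small diameter. Our main structural lemma (Lemma~\ref{lem:oneway}) shows that, after a constant number of preparatory steps, the one-way pairs inside each part form an \emph{acyclic} relation. Its proof turns a minimal counterexample into a drawing of $K_5$ in which disjoint edges do not meet.

Given a topological order, separating all one-way pairs is an instance of the linear cut problem~\cite{EJTT14,CM17}. We solve it by halving the order recursively with two thresholds per step. The vertices between the thresholds leave the recursion, so we again pay only $\O(\log\log n)$. To obtain separation, we mark vertices on both sides of every cut, as in~\cite{HHWZ25}.

\paragraph{The lower bound.}
We construct planar digraphs with a directed path of length zero, the \emph{spine}, such that every path going backwards along the spine has length at least $\kappa$. Still, any set of the unit-length edges with weight more than $\eta$, out of a total weight close to $1$, completes some backward path. To pass from $\kappa-1$ to $\kappa$, we reverse the graph and arrange many copies in a tree. The threshold $\eta$ does not change, and $\log n$ grows by a factor of roughly $1/\eta$.

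\section{Preliminaries}

Logarithms are base $2$, and $\ln$ is the natural logarithm. Planarity, minors and connected components refer to the underlying undirected graph. A \emph{root path} in a rooted tree is a path starting at the root. We use two classical facts.

\begin{fact}[\cite{LT79}; Lemma 2.3 of \cite{Tho04}]\label{fact:sep}
Given a planar graph with a rooted spanning tree and nonnegative vertex weights, one can find in polynomial time three root paths whose removal leaves only components with at most half of the total weight.
\end{fact}

\begin{fact}[van Kampen--Flores; see Section 5.1 of \cite{Mat03}]\label{fact:k5}
For every continuous map of $K_5$ into the plane, two vertex-disjoint edges have intersecting images.
\end{fact}

\paragraph{Splits and marks.}
A \emph{potential} on $U\subseteq V$ is a map $\varphi:U\to[-\infty,\infty]$ with $\varphi(v)\le\varphi(u)+d_e$ for every edge $e=(u,v)$ of $G[U]$. For example, the distance from a set of vertices, measured in any subgraph that contains $G[U]$, is a potential.

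Our algorithm maintains an ordered partition of $V$ into \emph{parts}, initially $(V)$. To \emph{split} a part $U$ by a potential $\varphi$ at a threshold $\theta\in\mathbb R$ is to replace $U$ by a \emph{high side}, on which $\varphi\ge\theta$, followed by a \emph{low side}, on which $\varphi\le\theta$. By default, ties go to the low side. The split \emph{$d$-marks} the vertices $v\in U$ with $|\varphi(v)-\theta|\le d$.

The \emph{mirror} of a procedure runs it on the reversed graph and reverses the order of its output. This replaces $(\varphi,\theta)$ by $(-\varphi,-\theta)$, so the mirror also consists of splits.

\begin{lemma}\label{lem:split}
After any sequence of splits, the following hold for every $d\ge0$.
\begin{enumerate}[noitemsep]
\item If an edge $e=(u,v)$ with $d_e\le d$ is cut, then $u$ is $d$-marked.
\item If $u,v$ are not $d$-marked and $\dist_G(u,v)\le d$, then the part of $u$ does not come after the part of $v$.
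\end{enumerate}
\end{lemma}

\begin{proof}
The split that cuts $e$ has $\varphi(u)\le\theta\le\varphi(v)\le\varphi(u)+d$, which gives the first item.

For the second, let $Q$ be a $u$--$v$ path of length at most $d$, and consider a split of a part that contains all of $Q$. If $u$ is on the low side, then $\varphi(u)<\theta-d$, so all of $Q$ is on the low side. If $v$ is on the high side, then $\varphi(v)>\theta+d$, so all of $Q$ is on the high side. Otherwise $u$ is placed before $v$, and later splits do not change this.
\end{proof}

\section{Upper Bound for Planar Digraphs}\label{sec:upper}

We prove a version in which only distances between terminals matter. The upper bounds of Theorems~\ref{thm:main} and~\ref{thm:sep} are the case $T=V$, where for Theorem~\ref{thm:sep} the $d$-marked vertices are left unclustered.

\begin{theorem}\label{thm:upper}
There is a randomized polynomial-time algorithm that, given a planar digraph $G$, a set $T$ of at most $k$ terminals $(k\ge4)$ and $D>0$, computes an ordered partition of $V$ by a sequence of splits. It has the following properties for every $0\le d\le D/184$.
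\begin{description}[labelindent=.5cm,noitemsep]
\item[Clustering probability:] Each vertex avoids being $d$-marked with probability at least $\exp(-\frac dD\cdot\O(\log\log k))$.
\item[Edge cutting probability:] Each edge $e$ is cut with probability at most $\frac{d_e}D\cdot\O(\log\log k)$.
\item[Separation property:] If $u,v$ are not $d$-marked and the part of $u$ comes after the part of $v$, then $\dist_G(u,v)>d$.
\item[Diameter property:] Terminals $u,v$ in the same part satisfy $\dist_G(u,v)\le D$.
\end{description}
\end{theorem}

\subsection{Overview of the Algorithm}

Fix
\[
\delta=D/46,\qquad h=3(\lfloor\log k\rfloor+1),\qquad\lambda=2\ln(h+1)/\delta.
\]
A \emph{random radius} is a fresh sample from the distribution on $[0,\delta]$ with density proportional to $e^{-\lambda r}$.

Call a procedure \emph{cheap} if it refines a given part $U$ by splits in polynomial time and, for all $v\in U$ and $d\le\delta/4$, does not $d$-mark $v$ with probability at least $\exp(-\frac d\delta\cdot\O(\log h))$. Suppose that we apply a constant number of cheap procedures one after another, each to some of the current parts and with fresh randomness. Then the conditional probabilities multiply, so the combined procedure is cheap.

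Algorithm~\ref{alg} is such a combination. Its subroutines are constructed below.

\begin{algorithm}[h]
\caption{Decomposing a planar digraph.}\label{alg}
\begin{enumerate}
\item Carve $V$ into subsets of out-balls (Lemma~\ref{lem:carve}).
\item Carve each part into subsets of in-balls (the mirror of Lemma~\ref{lem:carve}).
\item Each part $H$ with a terminal now has vertices $x,y\in V$ with $\dist_G(x,v)\le2\delta$ and $\dist_G(v,y)\le2\delta$ for all $v\in H$. For each such $H$, let $P$ be a shortest $x$--$y$ path in $G$, and do the following.
\begin{enumerate}[noitemsep]
\item Refine $H$ by isolating $P$ (Lemma~\ref{lem:path}).
\item In each resulting part disjoint from $P$, separate the one-way pairs (Lemma~\ref{lem:sym}).
\item Carve each part produced in (b) into subsets of out-balls (Lemma~\ref{lem:carve}).
\end{enumerate}
\end{enumerate}
\end{algorithm}

\subsection{Analysis of the Algorithm}

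The next lemma is a form of the standard analysis of truncated exponential radii. Its proof is in Appendix~\ref{app}.

\begin{lemma}\label{lem:exp}
Let $0\le d\le\delta/4$, and consider a process with at most $h$ rounds. In each round, a value $a\in[-\infty,\infty]$ is determined by the past, and then a random radius $r$ is drawn. The process \emph{fails} if $|r-a|\le d$, it stops if $r>a+d$, and otherwise it may continue. With probability at least $(h+1)^{-8d/\delta}$, the process never fails.
\end{lemma}

\paragraph{Carving out-balls.}
For a spanning forest $F$ of out-trees in $G[C]$, let $C^+$ be $G[C]$ together with a new \emph{apex} vertex adjacent to all roots of $F$. Call $C$ \emph{anchored} if it comes with such a forest in which all directed paths have length at most $\delta$, and $C^+$ is planar.

\begin{lemma}\label{lem:band}
There is a cheap procedure that refines a part $U$ into anchored parts.
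\end{lemma}

\begin{proof}
Fix $u\in U$ and let $\varphi=\dist_{G[U]}(u,\cdot)$. Sample $\theta\in[0,\delta)$ uniformly. Split at the thresholds $\theta+j\delta$, $j=0,1,\dots$, performing only splits with two nonempty sides. This produces bands on which $\varphi$ is finite, and one part on which $\varphi=\infty$. Repeat on the latter part until it is empty. A vertex has finite potential in only one repetition, where it is marked with probability at most $2d/\delta$. Since $1-2d/\delta\ge e^{-4d/\delta}$, the procedure is cheap.

Restrict a shortest-path tree of $G[U]$ from $u$ to a band $C$. This gives a forest whose paths have length at most $\delta$. In the band containing $u$, the forest is a single tree, so the apex has degree one. For any other band, the vertices in lower bands form a connected set that contains the parent of every root. Contracting this set shows that $C^+$ is a minor of $G$.
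\end{proof}

\begin{lemma}\label{lem:carve}
There is a cheap procedure that refines a part $U$ so that every resulting part $U'$ with a terminal has a center $c\in U$ with $\dist_{G[U]}(c,v)\le2\delta$ for all $v\in U'$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:band}. Then process each anchored part $C$ that contains a terminal as follows.

The forest $F$ and the apex form a spanning tree of $C^+$, rooted at the apex. Apply Fact~\ref{fact:sep} with weight one on each terminal. Without the apex, the root paths are at most three directed paths of length at most $\delta$, starting at roots $c_i$ of $F$. For each $i$ in turn, draw a random radius $r_i$, and split what remains of $C$ by $\dist_{G[C]}(c_i,\cdot)$ at $\delta+r_i$. Output the low side, with center $c_i$.

Now split the remainder into its connected components. To split off a component, use the potential that is $0$ on it and $\infty$ elsewhere, with threshold $\delta$. This marks no vertex. The balls cover the root paths, so each component $C'$ has at most half of the terminals of $C$.

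Each $C'$ is anchored by $F[C']$. Indeed, the balls in $G[C]$ together with the apex form a connected subset of $C^+$, and this subset contains the parent of every root of $F[C']$. So $(C')^+$ is a minor of $C^+$. We recurse on the components that contain a terminal and output the others.

A vertex $v$ takes part in at most $h$ splits with a random radius. In each, put $a=\dist_{G[C]}(c_i,v)-\delta$. Then $v$ is marked exactly when $|r_i-a|\le d$, and it leaves the recursion if $r_i>a+d$. Lemma~\ref{lem:exp} completes the proof.
\end{proof}

\paragraph{Separating ordered demands.}
The next two lemmas do not use planarity.

\begin{lemma}\label{lem:order}
Let $v_1,\dots,v_q$ be distinct terminals in a part $U$, and let $Z_1,\dots,Z_q\subseteq U$ satisfy
\[
\dist_{G[U]}(v_j,z)>2\delta\qquad\text{for all }j\ge i\text{ and }z\in Z_i.
\]
There is a cheap procedure after which, for every $i$, no part contains both $v_i$ and a vertex of $Z_i$.
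\end{lemma}

\begin{proof}
Call $i$ \emph{active} in a part that contains $v_i$ and a vertex of $Z_i$. We recurse on a part together with an interval $I$ that contains all its active indices. We start with $U$ and $\{1,\dots,q\}$, and stop when $I$ is empty.

Let $i$ be a median of $I$, and let $\varphi=\min_{j\ge i}\dist_{G[U]}(v_j,\cdot)$. Then $\varphi(v_j)=0$ for $j\ge i$, and $\varphi>2\delta$ on $Z_j$ for $j\le i$. Draw one random radius $r$, and split at $\delta+r$ and at $\delta-r$. This gives three parts.
\begin{itemize}[noitemsep]
\item Where $\varphi>\delta+r$, only indices $j<i$ can be active.
\item Where $\varphi\le\delta-r$, only indices $j>i$ can be active.
\item In the middle part, no index is active.
\end{itemize}
We output the middle part and recurse on the other two, with the corresponding halves of $I$.

The recursion has at most $h$ levels. For a vertex $v$, put $a=|\varphi(v)-\delta|$. If $v$ is marked, then $|r-a|\le d$. If $r>a+d$, then $v$ is in the middle part and leaves the recursion. So Lemma~\ref{lem:exp} applies.
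\end{proof}

\begin{lemma}\label{lem:path}
Let $P$ be a directed path of $G$ with length at most $4\delta$. There is a cheap procedure that refines a part $U$ so that, whenever a terminal $v$ shares a part with a vertex $u$ of $P$, both $\dist_G(v,u)$ and $\dist_G(u,v)$ are at most $6\delta$.
\end{lemma}

\begin{proof}
For a terminal $v\in U$, let $f(v)$ be the position of the first vertex $u$ of $P$ with $\dist_G(v,u)\le2\delta$, or $\infty$ if there is none. Let $Z(v)=\{u\in P\cap U:\dist_G(v,u)>6\delta\}$. Since $P$ has length at most $4\delta$, every vertex of $Z(v)$ has position less than $f(v)$. It is therefore at distance more than $2\delta$ from every terminal $v'$ with $f(v')\ge f(v)$.

So Lemma~\ref{lem:order} applies to the terminals sorted by $f$, and it gives the bound on $\dist_G(v,u)$. Applying the mirror procedure to every resulting part gives the other bound.
\end{proof}

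\paragraph{One-way pairs are acyclic.}
We now prove the main structural lemma.

\begin{lemma}\label{lem:oneway}
Let $P$ be a directed $x$--$y$ path of length at most $4\delta$ in a planar digraph $G$. Let $z_0,\dots,z_m$ be vertices, with $m\ge1$ and $z_m=z_0$, such that $\dist_G(x,z_i)\le2\delta$ and $\dist_G(z_i,y)\le2\delta$ for all $i$. Suppose that for every $i<m$ there is a $z_i$--$z_{i+1}$ path $Q_i$ of length at most $4\delta$ that is vertex-disjoint from $P$. Then $\dist_G(z_{i+1},z_i)\le42\delta$ for some $i$.
\end{lemma}

\begin{proof}
\emph{Cutting the plane open.} Fix a drawing of $G$ and cut the plane along $P$. That is, replace the edges and inner vertices of $P$ by a left and a right copy, and attach every other edge at $P$ to the copy on its own side. This creates a face incident to $x$ and $y$. (If $x=y$, take any face at $x$.) In this face, add new vertices $x',y'$ and edges $(x',x),(y,y')$ of length zero. Call the resulting plane digraph $G'$. Draw a curve $\Gamma$ from $x'$ to $y'$ that meets $G'$ only at its ends.

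From now on, paths and distances are in $G'$. A path between two of the $z_i$ projects to a walk of the same length in $G$, so it suffices to prove the conclusion in $G'$. The paths $Q_i$ are still present.

Put $a=6\delta$. Take a shortest $x$--$z_i$ path of $G$, keep the portion after its last vertex on $P$, and reach that vertex along the appropriate copy of $P$. This shows $\dist(x',z_i)\le a$, and symmetrically $\dist(z_i,y')\le a$. Fix a shortest-path out-tree from $x'$ and a shortest-path in-tree to $y'$. Write $A(z)$ for the $x'$--$z$ path in the first tree and $B(z)$ for the $z$--$y'$ path in the second. Suppose for contradiction that $\dist(z_{i+1},z_i)>7a$ for all $i$.

\medskip\noindent\emph{A minimal return.} Call a pair of indices $(p,q)$ with $p<q$ a \emph{return} if there are $s\in B(z_q)$ and $t\in A(z_p)$ with $\dist(s,t)\le2a$. The pair $(0,m)$ is a return, with $s=t=z_0$. Choose a return with $q-p$ minimal.

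Let $J$ be the walk with three segments: from $z_q$ along $B(z_q)$ to $s$, along a shortest path to $t$, and along $A(z_p)$ to $z_p$. It has length at most $4a$. It avoids $x'$ and $y'$, since no edge enters $x'$ or leaves $y'$. Put $u=z_{p+1}$ and $v=z_{q-1}$. We make three observations.

\begin{enumerate}[label=(\roman*)]
\item \emph{We have $\dist(u,z_q)>3a$ and $\dist(z_p,v)>3a$. In particular, $q-p\ge3$.}

Otherwise, together with $J$, we would get $\dist(z_{p+1},z_p)\le7a$ or $\dist(z_q,z_{q-1})\le7a$.

\item \emph{Let $p\le i<j\le q$ and $(i,j)\ne(p,q)$. Then $A(z_i)\cup Q_{i-1}$ is disjoint from $B(z_j)\cup Q_j$, where $Q_{p-1}$ and $Q_q$ are read as empty.}

Let $w$ be a common vertex. It is within distance $a$ from a vertex of $B(z_j)$, namely $w$ or $z_j$. Likewise, it reaches a vertex of $A(z_i)$ within distance $a$. So $(i,j)$ is a return, contrary to minimality.

\item \emph{The walk $J$ is disjoint from $A(z_i)$ and $B(z_i)$ for $p<i<q$, and from $Q_i$ for $p<i<q-1$.}

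Suppose $w\in J\cap A(z_i)$. If $w$ is on the first or second segment of $J$, then $(i,q)$ is a return, witnessed by $(w,w)$ or $(s,w)$ respectively. If $w$ is on the third segment, then $t\in A(w)\subseteq A(z_i)$ because these are tree paths, so $(s,t)$ is a witness. Symmetrically, a vertex of $J\cap B(z_i)$ makes $(p,i)$ a return.

Suppose $w\in J\cap Q_i$. The second segment has length at most $2a$. Hence $w$ is within distance $a$ from a vertex of $B(z_q)$, or $w$ reaches a vertex of $A(z_p)$ within distance $a$. In the first case $(i+1,q)$ is a return, and in the second case $(p,i)$ is one. Each of these returns contradicts minimality.
\end{enumerate}

\noindent\emph{A drawing of $K_5$.} Let $M$ be the $u$--$v$ walk $Q_{p+1}\cdots Q_{q-2}$. Map the vertices of $K_5$ to $x',y',u,v,z_q$, and map its edges as follows.
\[
\begin{array}{ll@{\qquad}ll@{\qquad}ll}
x'u:&A(u) & y'u:&B(u) & z_qu:&J,\text{ then }Q_p\\
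x'v:&A(v) & y'v:&B(v) & uv:&M\\
x'z_q:&A(z_p),\text{ then }J\text{ backwards} & y'z_q:&B(z_q) & vz_q:&Q_{q-1}\\
x'y':&\Gamma
\end{array}
\]
Two walks in a plane graph intersect only if they share a vertex. We check the fifteen pairs of vertex-disjoint edges of $K_5$.

The three pairs involving $x'y'$ have disjoint images, because the walks in the last column avoid $x'$ and $y'$. The walk $J$ is used only by edges at $z_q$, and by (iii) it misses the images of all edges not at $z_q$. So $J$ can be ignored in the remaining twelve pairs. The three intersections
\[
A(v)\cap Q_p,\qquad B(u)\cap Q_{q-1},\qquad A(v)\cap B(u)
\]
are empty by (i), since they would give $\dist(z_p,v)\le2a$, $\dist(u,z_q)\le2a$ and $\dist(u,z_q)\le3a$, respectively. The other nine are empty by (ii):
\begin{gather*}
A(u)\cap Q_{q-1},\quad Q_p\cap B(v),\quad A(z_p)\cap M,\quad M\cap B(z_q),\quad A(u)\cap B(v),\\
A(u)\cap B(z_q),\quad A(v)\cap B(z_q),\quad A(z_p)\cap B(u),\quad A(z_p)\cap B(v).
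\end{gather*}
This contradicts Fact~\ref{fact:k5}.
\end{proof}

\begin{lemma}\label{lem:sym}
Let $H$ and $P$ be as in step 3 of Algorithm~\ref{alg}, and let $U\subseteq H$ be a part disjoint from $P$. There is a cheap procedure that refines $U$ so that the following holds. If a terminal $v$ shares a part with a vertex $u$ and $\dist_{G[U]}(u,v)\le2\delta$, then $\dist_G(v,u)\le44\delta$.
\end{lemma}

\begin{proof}
For a terminal $v\in U$, let
\[
Z(v)=\{u\in U:\dist_{G[U]}(u,v)\le2\delta\text{ and }\dist_G(v,u)>44\delta\}.
\]
For terminals $v',v\in U$, write $v'\prec v$ if $\dist_{G[U]}(v',u)\le2\delta$ for some $u\in Z(v)$. In that case, the triangle inequality gives $\dist_{G[U]}(v',v)\le4\delta$ and $\dist_G(v,v')>42\delta$.

Paths in $G[U]$ avoid $P$, and $P$ has length at most $4\delta$. By Lemma~\ref{lem:oneway}, the relation $\prec$ has no cycles or loops. Number the terminals so that $v_j\prec v_i$ implies $j<i$, and apply Lemma~\ref{lem:order} with $Z_i=Z(v_i)$.
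\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Algorithm~\ref{alg} is cheap. Since $\log h=\O(\log\log k)$ and $\delta/4=D/184$, this gives the running time and the clustering probability. The separation property is the second item of Lemma~\ref{lem:split}. The first item, with $d=d_e$, gives the edge cutting probability when $d_e\le D/184$. For longer edges the bound is trivial.

It remains to prove the diameter property. If a part meets $P$ after step 3(a), then its terminals are within distance $12\delta$ of each other by Lemma~\ref{lem:path}. Any other final part with a terminal is carved in step 3(c) out of a part $U'$, which step 3(b) produced from a part $U\supseteq U'$. Its center $c$ lies in $U'$, and each of its terminals $v$ satisfies
\[
\dist_{G[U]}(c,v)\le\dist_{G[U']}(c,v)\le2\delta.
\]
Since $c$ and $v$ share the part $U'$, Lemma~\ref{lem:sym} gives $\dist_G(v,c)\le44\delta$. So any two of these terminals are within distance $46\delta=D$.
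\end{proof}

\begin{remark}\label{rem:genus}
For digraphs of orientable genus $g\ge1$, Theorem~\ref{thm:upper} holds with $\O(g\log\log k)$ in place of $\O(\log\log k)$. The procedure of Lemma~\ref{lem:band} produces parts $C$ for which $C^+$ has genus at most $g$. In such a graph, every rooted spanning tree has at most $4g$ root paths whose removal leaves a planar graph, by the tree-cotree decomposition~\cite{Epp03}. Apply Lemma~\ref{lem:path} to each of these paths in turn. Parts that meet a path are then finished. The others induce planar graphs, on which we run Algorithm~\ref{alg}.
\end{remark}

\section{Lower Bound for Planar Digraphs}\label{sec:lower}

The graphs in this section have \emph{light} and \emph{heavy} edges, and a directed path $p_0,\dots,p_N$ of light edges called the \emph{spine}. Given a set $S$ of heavy edges, a spine edge is \emph{alive} if it lies on a directed cycle whose heavy edges all belong to $S$. All of our lower bounds follow from the next theorem.

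\begin{theorem}\label{thm:lower}
Let $\kappa\ge1$ be an integer, $\eta\in(0,1)$, and $b=\lceil3\eta^{1-\kappa}\rceil$. There is a digraph as above, with nonnegative weights $w$ on its heavy edges, that has the following properties.
\begin{description}[labelindent=.5cm,noitemsep]
\item[Planarity:] It can be drawn in a disc with the spine along the boundary.
\item[Size:] It has at most $\kappa^b$ spine edges and at most $(2\kappa+1)\kappa^b$ vertices. The total weight of the heavy edges lies in $[0.95,1]$.
\item[Distance property:] Every path from $p_j$ to $p_i$ with $i<j$ has at least $\kappa$ heavy edges.
\item[Robustness property:] If no spine edge is alive for $S$, then $w(S)\le\eta$.
\end{description}
\end{theorem}

\subsection{Overview of the Construction}

Fix $\eta$. We define graphs $H(\kappa,b)$ for all integers $\kappa,b\ge1$, by induction on $\kappa$ and then on $b$. Each has an \emph{exit} vertex $t$ outside the spine. For the analysis, every spine edge also has a weight and a positive integer \emph{size}.

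The graph $H(1,b)$ is the triangle $p_0\to p_1\to t\to p_0$, in which only $(p_1,t)$ is heavy. The heavy edge has weight $1$. The spine edge $(p_0,p_1)$ has weight $1$ and size $1$.

For $\kappa\ge2$, the graph $H(\kappa,b)$ is built as follows (Figure~\ref{fig}).
\begin{enumerate}
\item Let $X$ be $H(\kappa-1,b)$ with all edges reversed. Write $x_0\to\dots\to x_M$ for its reversed spine and $s$ for its former exit. Let $w_i$ and $\ell_i$ be the weight and size of $(x_{i-1},x_i)$.
\item For $i=1,\dots,M$, let $Y_i$ be a copy of $H(\kappa,b-\ell_i)$, with exit $t_i$, if $\ell_i<b$. Otherwise let $Y_i$ be a single spine vertex, with no exit.
\item Let $a_1$ be a new vertex, and let $a_{i+1}$ be the last spine vertex of $Y_i$. Add the light edge $(a_1,s)$. For $i=1,\dots,M$, add the following light edges: an edge $f_i$ from $a_i$ to the first spine vertex of $Y_i$, the edge $(x_{i-1},a_i)$, and the edge $(t_i,x_i)$ if $t_i$ exists.
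\item The new spine consists of $f_1$, the spine of $Y_1$, $f_2$, the spine of $Y_2$, and so on. The new exit is $t=x_M$.
\item Give $f_i$ weight $\eta w_i$ and size $\ell_i$. Multiply the weights of the heavy edges of $X$ by $\eta$. Multiply all weights in $Y_i$ by $(1-\eta)w_i$, and add $\ell_i$ to all sizes in $Y_i$.
\end{enumerate}

\begin{figure}[h]
\centering
\begin{tikzpicture}[>=stealth,scale=1.15,v/.style={circle,fill,inner sep=1.3pt}]
\fill[gray!20] (0,2) rectangle (7,2.9);
\fill[gray!20] (1,0)--(3.5,0)--(2.2,1.2)--cycle;
\fill[gray!20] (4.5,0)--(7,0)--(5.7,1.2)--cycle;
\node at (5.2,2.5) {$X$};
\node at (2.25,.45) {$Y_1$};
\node at (5.75,.45) {$Y_2$};
\node[v,label=below:$a_1$] (a1) at (0,0) {};
\node[v] (b1) at (1,0) {};
\node[v,label=below:$a_2$] (a2) at (3.5,0) {};
\node[v] (b2) at (4.5,0) {};
\node[v,label=below:$a_3$] (a3) at (7,0) {};
\node[v,label=left:$t_1$] (t1) at (2.2,1.2) {};
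\node[v,label=left:$t_2$] (t2) at (5.7,1.2) {};
\node[v,label=above right:$x_0$] (x0) at (0,2) {};
\node[v,label=above:$x_1$] (x1) at (3.5,2) {};
\node[v,label=right:{$x_2=t$}] (x2) at (7,2) {};
\node[v,label=above:$s$] (s) at (0,2.9) {};
\draw[->,very thick] (a1)--node[below]{$f_1$}(b1);
\draw[->,very thick] (b1)--(a2);
\draw[->,very thick] (a2)--node[below]{$f_2$}(b2);
\draw[->,very thick] (b2)--(a3);
\draw[->] (x0)--(x1); \draw[->] (x1)--(x2);
\draw[->] (x0)--(a1); \draw[->] (x1)--(a2);
\draw[->] (t1)--(x1); \draw[->] (t2)--(x2);
\draw[->] (a1) to[bend left=45] (s);
\end{tikzpicture}
\caption{The recursive step for $M=2$. The new spine is bold. All heavy edges lie in the shaded subgraphs.}\label{fig}
\end{figure}

\subsection{Analysis of the Construction}

All claims about $H(\kappa,b)$ are proved by the induction used to define it. They are immediate for $\kappa=1$.

\paragraph{Planarity.}
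We maintain a drawing in a disc with the spine and the exit on the boundary. Draw the new spine from left to right on a horizontal line. Draw $X$ in a box above it, reflected if necessary, with $x_{i-1}$ on the bottom side directly above $a_i$ and with $s$ on the left side. The edges $(x_{i-1},a_i)$ are vertical, and $(a_1,s)$ passes on the far left. The graph $Y_i$ and the edge $(t_i,x_i)$ fit into the rectangle with corners $a_i,a_{i+1},x_i,x_{i-1}$. The spine and $x_M$ lie on the outer face, as required.

\paragraph{Size.}
\begin{lemma}\label{lem:size}
Let $q=\eta^{\kappa-1}$. All sizes in $H(\kappa,b)$ are at most $b$. For $1\le j\le b$, there are $(\kappa-1)^{j-1}$ spine edges of size $j$, and their total weight is $q(1-q)^{j-1}$, where $0^0=1$. The heavy edges have the same total weight as the spine edges. If there are $N$ spine edges, there are at most $(2\kappa+1)N$ vertices.
\end{lemma}

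\begin{proof}
The bound on sizes follows from step 2. The claimed counts and weights are the coefficients of $z^j$ in
\[
N_\kappa(z)=\frac{z}{1-(\kappa-1)z}\qquad\text{and}\qquad W_\kappa(z)=\frac{\eta^{\kappa-1}z}{1-(1-\eta^{\kappa-1})z}.
\]
These series satisfy $N_\kappa=N_{\kappa-1}(1+N_\kappa)$ and $W_\kappa=W_{\kappa-1}(\eta+(1-\eta)W_\kappa)$. Up to degree $b$, these are exactly the recurrences given by step 5.

By induction, the heavy edges of $X$ have the same total weight as the edges $f_i$, and the heavy edges of $Y_i$ have the same total weight as its spine edges. Finally, the number of vertices is at most $(2\kappa-1)M+1+M+(2\kappa+1)(N-M)\le(2\kappa+1)N$.
\end{proof}

In particular, $N\le\kappa^b$ and the total weight is $1-(1-q)^b\le1$. For $b=\lceil3/q\rceil$, the total weight is at least $1-e^{-3}>0.95$.

\paragraph{Distance property.}
\begin{lemma}\label{lem:dist}
The following hold in $H(\kappa,b)$.
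\begin{enumerate}[noitemsep]
\item For every heavy edge, there are light paths from $p_0$ to its tail and from its head to $t$.
\item Every path from the spine to $t$ has a heavy edge.
\item Every path from $p_j$ to $p_i$ with $i<j$ has at least $\kappa$ heavy edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Because $X$ is reversed, each of its heavy edges has light paths from $s$ and to $x_M$. Prepend the edge $(a_1,s)$. A heavy edge of $Y_i$ has a light path from the first spine vertex of $Y_i$, which we reach along the spine. It also has a light path to $t_i$, which we extend through $x_i,\dots,x_M$. This proves the first item.

For the other items, it suffices to consider paths with no inner vertex on the spine. Indeed, a path to $t$ ends with such a path, and a path going backwards along the spine contains such a path that also goes backwards. The only edges leaving $X$ are the edges $(x_{j-1},a_j)$, which end on the spine. So there are four possibilities.
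\begin{itemize}
\item The path is an edge $f_i$. Then it goes forwards.
\item The path lies in one $Y_i$. Then it does not reach $t$, and the third item holds by induction.
\item The path starts with $(a_1,s)$. It cannot go backwards, as $a_1=p_0$. If it ends at $x_M$, it has a heavy edge by the second item for $H(\kappa-1,b)$, read in reverse.
\item The path runs inside some $Y_i$ from the spine to $t_i$, and then enters $X$ at $x_i$. It has a heavy edge before $t_i$, which gives the second item. If it goes backwards, it ends at some $a_j$ with $j\le i$. Then it runs inside $X$ from $x_i$ to $x_{j-1}$, which takes $\kappa-1$ more heavy edges.\qedhere
\end{itemize}
\end{proof}

\paragraph{Robustness property.}
\begin{lemma}\label{lem:robust}
Let $\alpha(S)$ be the total weight of the spine edges of $H(\kappa,b)$ that are alive for $S$. Then
\[
w(S)\le\eta+(1-\eta)\,\alpha(S).
\]
\end{lemma}

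\begin{proof}
Let $\sigma_X$ and $\alpha_X$ be the weight of $S\cap E(X)$ and the weight of the edges $(x_{i-1},x_i)$ that are alive within $X$, both before rescaling. Define $\sigma_i$ and $\alpha_i$ in the same way for $Y_i$. Reversal preserves cycles, so the induction hypothesis applies to $X$ as well as to the $Y_i$.

Let $I$ be the set of indices $i$ for which $Y_i$ contains an edge of $S$, and let $\mu=\sum_{i\in I}w_i$. Suppose that $i\in I$ and that $(x_{i-1},x_i)$ is alive within $X$. Then $f_i$ is alive. Indeed, by the first item of Lemma~\ref{lem:dist}, we can walk from the head of $f_i$ to $t_i$ using only one heavy edge, chosen from $S$. We continue to $x_i$, follow the cycle in $X$ to $x_{i-1}$, and return to $a_i$.

The indices outside $I$ have total weight at most $1-\mu$. Hence
\[
\alpha(S)\ge\eta(\alpha_X-1+\mu)+(1-\eta)\sum_{i\in I}w_i\alpha_i.
\]
Using the induction hypothesis and then this inequality, we get
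\begin{align*}
w(S)&=\eta\sigma_X+(1-\eta)\sum_{i\in I}w_i\sigma_i\\
&\le\eta^2+(1-\eta)\Big(\eta\alpha_X+\eta\mu+(1-\eta)\sum_{i\in I}w_i\alpha_i\Big)\\
&\le\eta^2+(1-\eta)\big(\alpha(S)+\eta\big)=\eta+(1-\eta)\,\alpha(S).\qedhere
\end{align*}
\end{proof}

This completes the proof of Theorem~\ref{thm:lower}.

\paragraph{Lower bounds for decompositions.}
Let $n$ be large and put $\Lambda=\log\log n$. We always choose $\kappa\le\Lambda$ and $\eta^{1-\kappa}\le\sqrt{\log n}$, so the graph of Theorem~\ref{thm:lower} has $n^{o(1)}$ vertices. Let $R$ be five times its number of edges. All lengths below are positive integers.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Take $\eta=1/4$ and $\kappa-1=\lfloor\Lambda/4\rfloor$. Give light edges length $1$ and heavy edges length $R$, and let $D=(\kappa-1)R$.

Suppose that there is an LDD with loss at most $(\kappa-1)/2$, and let $S$ be the set of uncut heavy edges. Each heavy edge is cut with probability at most $1/2$, so $\E[w(S)]\ge0.475$.

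Each light edge is cut with probability at most $1/(2R)$. So with probability at least $9/10$, no light edge is cut. In that case, an alive spine edge would lie on an uncut cycle, and hence inside one cluster. This is impossible, because the distance from its head to its tail is at least $\kappa R>D$. The robustness property gives $\E[w(S)]\le1/4+1/10$, a contradiction.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:sep}]
Let $\rho\in[1,\sqrt n]$ be the desired ratio. We will choose $\kappa$ and an integer $m\ge1$ with $(\kappa-1)m>2\rho$. Give light edges length $1$, and replace each heavy edge $e$ by a path of $m$ edges of length $R$. Call the tails of these $m$ edges the \emph{representatives} of $e$. Put $d=2R$ and $D=\rho d$.

Consider a random $d$-separated partial clustering of diameter $D$ in which each vertex is clustered with probability at least $\pi$. Let $S$ be the set of heavy edges whose representatives are all clustered.

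Suppose that some spine edge is alive. On its cycle, each representative is within distance $d$ of the next one. By separation, the position of their clusters never decreases along the cycle, so they all share a cluster. Consider the tails of the first and the last heavy edge after the spine edge. By the distance property, every path from the former to the latter uses at least $\kappa-1$ heavy edges. Their distance is thus at least $(\kappa-1)mR>D$, a contradiction.

So $w(S)\le\eta$ always holds, and some heavy edge lies in $S$ with probability at most $\eta/0.95\le2\eta$. There are two cases.
\begin{itemize}
\item If $\rho\le\Lambda/12$, take $m=1$, $\kappa-1=\lfloor2\rho\rfloor+1\le3\rho$, and $\eta=2^{-\Lambda/(6\rho)}\le1/4$. Then $\pi\le2\eta\le\sqrt\eta=2^{-\Lambda/(12\rho)}$.
\item If $\rho>\Lambda/12$, take $\eta=1/4$, $\kappa-1=\lfloor\Lambda/4\rfloor$, and $m=\lfloor2\rho/(\kappa-1)\rfloor+1=\O(\rho/\Lambda)$. A union bound gives $1-m(1-\pi)\le1/2$. Hence $\pi\le1-\frac1{2m}\le\exp(-\Omega(\Lambda/\rho))$.
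\end{itemize}
In both cases, the graph has at most $m\cdot n^{o(1)}\le n$ vertices.
\end{proof}

\section{Integrality Gaps in Planar Digraphs}\label{sec:gaps}

In this section we prove Theorem~\ref{thm:gaps}. All three relaxations minimize $\sum_ec_ex_e$ over $x\ge0$, where $c_e$ is the cost of $e$. Write $\dist_x$ for distances under the lengths $x$. The constraints are as follows.
\begin{itemize}[noitemsep]
\item Symmetric multicut: $\dist_x(s_i,t_i)+\dist_x(t_i,s_i)\ge1$ for each pair.
\item Subset feedback arc set: each directed cycle through a special edge has $x$-length at least $1$.
\item Directed Steiner tree: for each terminal, the capacities $x$ support a unit flow from the root to it.
\end{itemize}

\paragraph{Upper bounds.}
Solve the relaxation and apply Theorem~\ref{thm:upper} with lengths $x$ and $D=1/3$. The terminals are the at most $2k$ endpoints of the pairs or special edges. Delete the cut edges. Their expected cost is $\O(\log\log k)\sum_ec_ex_e$, and every remaining strongly connected component lies within one part. A pair in one part would have round-trip distance at most $2/3$, so we obtain a symmetric multicut.

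For subset feedback arc set, also delete the special edges with $x_e\ge1/2$, at cost at most $2\sum_ec_ex_e$. A special edge $e=(u,v)$ that remains on a cycle would satisfy $x_e+\dist_x(v,u)<1/2+1/3$, which violates a constraint.

\paragraph{Lower bounds for the cut problems.}
Take the graph of Theorem~\ref{thm:lower} with $\eta=1/4$. Its $k$ spine edges are the special edges, and their endpoints are the pairs. The size bound gives $\kappa=\Omega(\log\log k)$. Let heavy edges cost their weight and light edges cost $1$.

Set $x_e=1/\kappa$ on heavy edges and $x_e=0$ on light edges. By the distance property, this is feasible for both relaxations, and it costs at most $1/\kappa$. An integral solution either deletes a light edge, or keeps a set $S$ of heavy edges for which no spine edge is alive. Its cost is therefore at least $0.95-0.25=0.7$.

\paragraph{Lower bound for directed Steiner tree.}
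We use the planar dual of this instance. It is convenient to require paths from the terminals to the root; reversing all edges gives the usual form.

Draw the graph so that the outer face is on the right of the spine. For each edge $e$, add a dual edge $e^*$ of cost $c_e$ from the face on its left to the face on its right, and an opposite dual edge of cost $0$. The root is the outer face. The terminals are the other faces incident to spine edges, so there are at most $k$ of them.

A directed cycle through a spine edge has its interior on the left and encloses a terminal. The path from this terminal to the root must use $e^*$ for some edge $e$ of the cycle. Hence every integral solution yields a subset feedback arc set of the same cost, which is at least $0.7$.

For a fractional solution, give $e^*$ capacity $x_e$ and every opposite edge capacity $1$. The cost is at most $1/\kappa$. Consider the terminal to the left of $(p_{i-1},p_i)$, and let $\varphi=\min(1,\dist_x(p_i,\cdot))$. Across each edge $(u,v)$, send $\varphi(v)-\varphi(u)$ units of flow from left to right, using the opposite dual edge for negative amounts. This respects the capacities. It is a circulation, because the differences sum to zero around every face.

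Since $\varphi(p_i)=0$ and $\varphi(p_{i-1})=1$, one unit crosses $(p_{i-1},p_i)$ from the root to the terminal. Removing it leaves a unit flow from the terminal to the root. So the solution is feasible, and the gap is at least $0.7\kappa=\Omega(\log\log k)$. This completes the proof of Theorem~\ref{thm:gaps}.\qed

\appendix
\section{Missing Proof from Section~\ref{sec:upper}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:exp}]
Let
\[
\tau=\frac{e^{-\lambda\delta}}{1-e^{-\lambda\delta}}=\frac1{h(h+2)},\qquad
\gamma=e^{-2\lambda d}=(h+1)^{-4d/\delta},\qquad
\Phi(x)=\Pr(r>x)+\tau.
\]
On $[0,\delta]$ we have $\Phi(x)=e^{-\lambda x}/(1-e^{-\lambda\delta})$, and $\Phi$ is constant on each side of this interval. Hence $\Phi(a-d)\le\Phi(a+d)/\gamma$ for every $a$. Conditioned on the past, a round therefore fails with probability
\[
\Phi(a-d)-\Phi(a+d)\le(1/\gamma-1)\big(\Pr(r>a+d)+\tau\big).
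\]

End the process at its first failure, and let $p$ be the probability of a failure. The events that a given round has $r>a+d$ are disjoint from each other and from failure, so their total probability is at most $1-p$. Summing over the rounds gives $p\le(1/\gamma-1)(1-p+h\tau)$, which rearranges to
\[
p\le(1-\gamma)(1+h\tau).
\]
Since $d\le\delta/4$, we have $\gamma\ge1/(h+1)\ge h\tau$. Thus $p\le1-\gamma^2=1-(h+1)^{-8d/\delta}$.
\end{proof}

\end{document}
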